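\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{{\rm e}}
\newcommand{\one}{\mathbf 1}
\newcommand{\F}{\mathcal F}
\newcommand{\err}{\mathcal E}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{The critical window of the Bak--Sneppen model\\ on high-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the stationary Bak--Sneppen model on a large torus, almost all fitnesses lie above a threshold $t_c$. This was proved recently by H\'enard. The finite-size scaling at the threshold has been understood only for the random neighbor model, which has no geometry.

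We determine this scaling for the sufficiently spread-out model in every dimension $d>4$, and for the nearest-neighbor model in sufficiently high dimension. On a torus with $V$ sites, the threshold is rounded over a window of width $V^{-1/2}$ around the critical value of $\Z^d$. The number of fitnesses below a level in this window, divided by a multiple of $\sqrt V$ and observed on the time scale $V$, converges to a stationary reflected Ornstein--Uhlenbeck process. At $t_c$ the limiting law is half-normal. We also obtain explicit scaling functions for the minimal fitness and for the duration of avalanches.
\end{abstract}

\section{Introduction and results}

The Bak--Sneppen model \cite{BS} is one of the basic examples of self-organized criticality. Every site of a finite graph carries a fitness, and at each step the least fit site and its neighbors receive new fitnesses. Although there is no parameter to tune, simulations show that a sharp threshold appears \cite{BS,PMB}. Meester and Znamenski \cite{MZ03,MZ04} related this threshold to critical values of avalanches. H\'enard \cite{Hen} completed their program for nearest-neighbor tori of every dimension: in equilibrium, any fixed number of fitnesses become independent, each with the original law conditioned to exceed a critical value $t_c$.

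Thus only $o(V)$ of the $V$ sites have fitness below $t_c$. These exceptional sites drive the dynamics, so it is natural to ask how many there are and how they evolve. In the \emph{random neighbor model} \cite{FSB}, where the neighbors are drawn from the whole system at each step, their number has order $\sqrt V$ and a Gaussian profile \cite{BDFJW}. On lattices, finite-size scaling has been studied numerically (see, e.g., \cite{CSY,GD}), and even the dimension at which mean-field behavior sets in has been disputed: it is $8$ according to \cite{DMV}, and $4$ according to \cite{BP}. We know of no rigorous result on the finite-size scaling. This paper identifies the scaling limit at the threshold on high-dimensional tori.

\subsection{The Bak--Sneppen model in high dimensions}

Let $\mathcal N\subset\Z^d$ be a set of $n$ sites containing the origin. We work in two settings.
(a) In the \emph{nearest-neighbor model}, $\mathcal N$ consists of the origin and its $2d$ neighbors.
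(b) In the \emph{spread-out model} with parameters $n\ge2$ and $L$, it consists of the origin and a uniformly chosen set of $n-1$ other sites of $[-L,L]^d$.

An \emph{update} at $x$ \emph{refreshes} the sites of $x+\mathcal N$, that is, it gives them independent ${\rm Exp}(1)$ fitnesses. Each update uses an independent copy of $\mathcal N$. The Bak--Sneppen chain always updates at the site of minimal fitness. The usual version with uniform fitnesses is obtained by the map $t\mapsto1-\e^{-t}$. On the torus $\T=(\Z/r\Z)^d$, of volume $V=r^d$, the chain has a unique stationary law $\pi$.

To define the \emph{$t$-avalanche} on $\Z^d$, set all fitnesses to $+\infty$, update at the origin, and run the chain until all fitnesses exceed $t$. The \emph{duration} $T_t$ is the number of updates, and the \emph{range} $\xi_t$ is the set of refreshed sites. Let $g_t(x)$ be the expected number of updates at $x$, and let
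\[
\tau_t(x)=\P(x\in\xi_t),\qquad R_t=\E|\xi_t|,\qquad D_t=\E T_t,\qquad t_c=\sup\{t\colon D_t<\infty\}.
\]
In the nearest-neighbor model, $t_c$ is the threshold of \cite{Hen}. The corresponding objects on the torus carry a superscript $\T$.

Write $\hat g(k)=\sum_xg(x)\e^{ik\cdot x}$ for $k\in[-\pi,\pi]^d$, and $|\cdot|$ for the Euclidean norm. We derive our results from the following \emph{infrared condition}:
\begin{equation}\label{IR}
d\ge5,\qquad t_c<\infty,\qquad \hat g_t(k)\le\frac{C}{t_c-t+|k|^2}\quad\text{for all $t<t_c$ and all $k$.}
\end{equation}
In Theorem~\ref{thmIR} we prove \eqref{IR} for the nearest-neighbor model with $d$ large, and for the spread-out model with any $d\ge5$ and $L$ large. In these two cases all our results are unconditional.

\subsection{Main results}

The model enters the limits only through $t_c$ and two positive constants,
\begin{equation}\label{consts}
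z=\lim_{t\uparrow t_c}\frac{R_t}{D_t},\qquad a=\lim_{t\uparrow t_c}\Big(\frac{\E|\xi_t|^2}{2R_t^3}\Big)^{1/2},
\end{equation}
whose existence is part of Theorem~\ref{thmLattice}. For $\lambda\in\mathbb R$ and $\theta>-1$, let
\[
I_\theta(\lambda)=\int_0^\infty x^\theta\,\e^{\lambda x-x^2/2}\,dx .
\]
The \emph{reflected Ornstein--Uhlenbeck process} is the solution $X\ge0$ of
\begin{equation}\label{OU}
dX_u=(\lambda-X_u)\,du+\sqrt2\,d\mathcal B_u+d\Lambda_u,
\end{equation}
where $\mathcal B$ is a Brownian motion, and $\Lambda$ is non-decreasing and grows only when $X=0$. Its unique invariant law has density $\e^{\lambda x-x^2/2}/I_0(\lambda)$ on $[0,\infty)$.

\begin{theorem}[Sites below the threshold]\label{thmOU}
Assume \eqref{IR}. Fix $\lambda\in\mathbb R$ and let $t=t_c+\lambda a/\sqrt V$. Let $N_j$ be the number of sites with fitness at most $t$ after $j$ steps of the stationary chain on $\T$. As $r\to\infty$, the process
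\[
\Big(\frac{N_{\lfloor uV/z\rfloor}}{a\sqrt V}\Big)_{u\ge0}
\]
converges in distribution, in the Skorokhod space, to the stationary solution of \eqref{OU}. In particular, for $t=t_c$, the variable $N_0/(a\sqrt V)$ converges to the absolute value of a standard normal variable.
\end{theorem}

Our second theorem describes the upper edge of the distribution of the minimal fitness, and the cutoff that the torus imposes on avalanches.

\begin{theorem}[Avalanches in the critical window]\label{thmAval}
Assume \eqref{IR}. Fix $\lambda\in\mathbb R$, let $t=t_c+\lambda a/\sqrt V$, and let $r\to\infty$.\\
(a) We have
\[
\pi(\text{all fitnesses exceed }t)=\frac1{D^\T_t}=\frac{az+o(1)}{I_0(\lambda)\sqrt V}.
\]
(b) For every $\theta>0$,
\[
a\sqrt V\;\E\big[1-\e^{-\theta zT^\T_t/V}\big]\to\frac{I_\theta(\lambda)}{I_{\theta-1}(\lambda)} .
\]
In particular, for every $y>0$,
\[
a\sqrt V\;\P\big(T^\T_{t_c}>yV/z\big)\to\sqrt{\frac{2}{\pi(\e^{2y}-1)}}\,.
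\]
\end{theorem}

\subsection{Related results on subcritical avalanches}

The proofs of the main results use three theorems about levels below $t_c$. Except in Section~\ref{secIR}, constants $c,C$ may depend on the model, but not on $r$ or on the level. We write $\asymp$ for equality up to such constants.

\begin{theorem}[Avalanches on the lattice]\label{thmLattice}
Assume \eqref{IR}. The limits in \eqref{consts} exist and lie in $(0,\infty)$. For $t<t_c$:\\
(a) $R_t\asymp D_t\asymp(t_c-t)^{-1}$, and more precisely
\[
(t_c-t)R_t=1+O(R_t^{-1/4}),\qquad R_t/D_t=z+O(R_t^{-1/4});
\]
(b) $\E T_t^2\le CR_t^3$, and $\E|\xi_t|^m\le C_mR_t^{2m-1}$ for every integer $m\ge1$;\\
(c) $\sum_{|y|>\varrho}\tau_t(y)\le CR_t\exp(-c\varrho/\sqrt{R_t})$ for all $\varrho>0$.
\end{theorem}

\begin{theorem}[Avalanches on the torus]\label{thmTorus}
Assume \eqref{IR}. Let $s<t_c$ satisfy $V^{0.49}\le R_s\le V^{1/2}$, and put $\varepsilon=R_s^2/V+V^{-0.03}$. For large $r$,
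\[
\sum_{y\in\T}\Big|\tau^\T_s(y)-\frac{R_s}V\Big|\le C\varepsilon R_s,\qquad
\frac{D^\T_s}{D_s}=1-O(\varepsilon),\qquad
\frac{\E|\xi^\T_s|^2}{\E|\xi_s|^2}=1-O(\sqrt\varepsilon).
\]
\end{theorem}

\begin{theorem}[Infrared bound]\label{thmIR}
Condition \eqref{IR} holds for the nearest-neighbor model if $d\ge d_0$, where $d_0$ is an absolute constant. It holds for the spread-out model if $d\ge5$, $n\ge2$ and $L\ge L_0(d,n)$.
\end{theorem}

\subsection{Discussion}

\paragraph{The random neighbor model.}
In this model $N_j$ is itself a Markov chain, which was analyzed in \cite{BDFJW,BJW}. It is a nearly critical random walk with a restoring drift of order $N_j/V$, because an update may refresh a second site of low fitness. This accounts for the scales $\sqrt V$ and $V$, and for the form of \eqref{OU}.

\paragraph{High-dimensional tori.}
On a torus $N_j$ is not Markov, since sites of low fitness are clustered around the minimum. We therefore observe the chain only at the ends of $s$-avalanches, for a level $s$ slightly below the window. Such an avalanche is small compared to the torus, but by Theorem~\ref{thmTorus} it refreshes most sites with nearly the same probability. At the observation times, the sites with fitness in $(s,t]$, other than the minimum, are dominated by a sparse Bernoulli field, so the remaining non-uniformity does not matter. This restores the drift of the random neighbor model.

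The locking thresholds and the nested structure of avalanches are taken from \cite{Mas,MZ03,MZ04,PMB}. The overlap of two independent ranges also plays a central role in \cite{Hen}. We adapt three methods from percolation: tree-graph bounds \cite{AN}, the bootstrap proof of an infrared bound \cite{HS}, and the lifting of a cluster from the torus to the lattice, with an error given by a diagram that wraps around the torus (see \cite[Proposition~2.1]{HH} and \cite[Proposition~2.1]{HSa}).

\paragraph{Open problems.}
We do not prove \eqref{IR} for the nearest-neighbor model with $5\le d<d_0$, so there our results remain conditional. The width of the window for $d\le4$ is not addressed here.

\paragraph{Organization of this paper.}
Section~\ref{secPrel} contains the preliminaries. In Sections~\ref{secOU} and~\ref{secAval} we deduce Theorems~\ref{thmOU} and~\ref{thmAval} from Theorems~\ref{thmLattice} and~\ref{thmTorus}. The latter are proved in Sections~\ref{secLattice} and~\ref{secTorus}, and Theorem~\ref{thmIR} in Section~\ref{secIR}.

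\section{Preliminary results}\label{secPrel}

\subsection{Previous results}

The facts in this subsection go back to \cite{MZ03,MZ04}; see also \cite[Section~2]{Hen}. We recall the arguments, which apply equally to random neighborhoods.

Let $\mathcal G_j$ record the locations, the neighborhoods and the minimal fitnesses of the updates up to step $j$. The \emph{locking threshold} $Y_j(x)$ is the largest of the minimal fitnesses selected since $x$ was last refreshed, with $Y_j(x)=0$ if $x$ is refreshed at step $j$.

\begin{lemma}[Locking thresholds]\label{lemLock}
Given the initial configuration and $\mathcal G_j$, the fitnesses of the sites that have been refreshed are independent, with laws $Y_j(x)+{\rm Exp}(1)$. If we also condition on the location and the value $y$ of the current minimum, then this remains true for the other such sites, with $Y_j(x)$ replaced by $\max(Y_j(x),y)$.
\end{lemma}

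\begin{proof}
The second statement follows from the first by lack of memory, and it implies the first at step $j+1$.
\end{proof}

In particular, given the course of a finite $t$-avalanche, the fitnesses that it leaves in its range are independent with law $t+{\rm Exp}(1)$. When the level is raised past the smallest of them, a new avalanche starts there. Thus $(\xi_t,T_t)$ starts from $(\mathcal N,1)$ and is a jump process in $t$: for each $x\in\xi_t$, at rate one,
\begin{equation}\label{jump}
(\xi_t,T_t)\longrightarrow\big(\xi_t\cup(x+\xi_t'),\,T_t+T_t'\big),
\end{equation}
where $(\xi_t',T_t')$ is an independent $t$-avalanche.

Let $q(x)=\P(x\in\mathcal N)$, $J=q-\delta_0$ and $\rho_t(x,y)=\P(x,y\in\xi_t)$. For $t<t_c$, the jump description gives $\partial_tg_t=\tau_t*g_t$ with $g_0=\delta_0$. Hence
\begin{equation}\label{eqg}
g_t=\exp_*(M_t):=\sum_{j\ge0}\frac{M_t^{*j}}{j!},\qquad M_t=\int_0^t\tau_u\,du,\qquad \partial_tD_t=R_tD_t .
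\end{equation}
Thus $g_t/D_t$ is a compound Poisson law, $M_t$ has mass $\log D_t$, and $D_t^{-1}\le\hat g_t(k)\le D_t$. Similarly $\tau_0=q$ and
\begin{equation}\label{eqtau}
\partial_t\tau_t=\tau_t*\tau_t-O_t,\qquad O_t(y)=\sum_x\rho_t(x,y)\tau_t(y-x).
\end{equation}
These functions have the symmetries of the lattice. They and their Fourier transforms are continuous in $t$, by dominated convergence. The same equations hold on $\T$ for all $t$.

On the torus, $D_t^\T<\infty$, because $V$ consecutive updates whose new fitnesses all exceed $t$ end the avalanche. The times at which all fitnesses exceed $t>0$ cut the trajectory into $t$-avalanches, which are i.i.d.\ up to translation. Each covers $\T$ with positive probability, and the chain then regenerates. So $\pi$ exists and is unique, and Lemma~\ref{lemLock} applies to all sites of the stationary chain indexed by $\Z$. By renewal theory,
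\begin{equation}\label{Kac}
\pi(\text{all fitnesses exceed }t)=1/D^\T_t,
\end{equation}
and the $t$-avalanche containing a given update of the stationary chain has the duration-biased law.

\subsection{Tree bounds}

Let $G_t=q*g_t$. Let $\kappa=\delta_0$ in the nearest-neighbor model and $\kappa=q$ in the spread-out model.

\begin{lemma}\label{lemTree}
For $0\le s\le t<t_c$:\\
(a) $R_s\ge1/(t_c-s)$;\\
(b) $\tau_t\le\tau_s*\exp_*(M_t-M_s)$, $\ \tau_t\le G_t$, and $\tau_t-\delta_0\le J*g_t$;\\
(c) $\rho_t(x,y)\le\sum_w(\kappa*g_t)(w)\,G_t(x-w)\,G_t(y-w)$.
\end{lemma}

\begin{proof}
(a) For $u>s$, a $u$-avalanche is a sequence of $\nu$ i.i.d.\ $s$-avalanches, where $\nu$ is a stopping time. Each of them, except the first, uses up a fitness in $(s,u]$ left by an earlier one. Each leaves at most $(u-s)R_s$ such fitnesses on average. By Wald's identity, $\E[\nu\wedge j]\le1+(u-s)R_s\E[\nu\wedge j]$ for all $j$. Hence $D_u=D_s\E\nu<\infty$ if $(u-s)R_s<1$. With $s=0$ this also shows that $t_c>0$.

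(b) The first bound follows from $\partial_t\tau_t\le\tau_t*\tau_t$, and the second is the case $s=0$. For the third, note that a site $y\ne0$ is first refreshed by an update at another site, and that the expected number of such refreshments is $(J*g_t)(y)$.

(c) A jump that completes the pair $\{x,y\}$ either covers both sites, or covers one while the other is already in the range. Therefore
\[
\partial_t\rho_t(x,y)\le\sum_w\big[\tau_t(w)\rho_t(x-w,y-w)+\rho_t(w,y)\tau_t(x-w)+\rho_t(x,w)\tau_t(y-w)\big].
\]
The right side is a positive linear operator applied to $\rho_t$, of norm at most $3R_t$ on bounded functions. By \eqref{eqg}, the claimed bound solves the corresponding equation, so it suffices to check $t=0$. We have $\rho_0(x,y)\le q(x)q(y)$, except when $x=y$ in the spread-out model. In that case the term $w=x$ gives $q(x)=\rho_0(x,x)$.
\end{proof}

\subsection{Lifting avalanches from the torus to the lattice}

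\begin{proposition}[Coupling]\label{prCoupling}
Let $t<t_c$, and let $r$ be so large that $\mathcal N$ always projects injectively to $\T$. There is a coupling in which $T_t^\T\le T_t$ and $\xi_t^\T$ is contained in the projection of $\xi_t$. Moreover, $\Gamma_t=R_t-R_t^\T$ satisfies
\begin{equation}\label{deficit}
0\le\Gamma_t\le nD_t^2\int_0^t\frac{W_u}{D_u}\,du,\qquad\text{where}\quad W_u=\sum_{m\in\Z^d\setminus\{0\}}G_u^{*3}(rm).
\end{equation}
\end{proposition}

\begin{proof}
To every finite avalanche on $\Z^d$ we assign a set $\tilde\xi\subseteq\xi$ that projects injectively, and an integer $\tilde T\le T$. We use induction on the duration. If $T=1$, then $(\tilde\xi,\tilde T)=(\xi,1)$. At a jump \eqref{jump} with $x\notin\tilde\xi$ nothing changes. If $x\in\tilde\xi$, we add $\tilde T'$ to $\tilde T$, and we add to $\tilde\xi$ those points of $x+\tilde\xi'$ that are not congruent modulo $r$ to a point of $\tilde\xi$.

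The projection of $\tilde\xi_t$, together with $\tilde T_t$, then follows the rule \eqref{jump} on $\T$, with independent copies of itself attached. This rule determines the law. Indeed, the probability of a state of duration $j$ solves a linear differential equation whose source involves only durations less than $j$. So we have constructed $(\xi^\T_t,T_t^\T)$.

A point $y\in x+\xi'$ can enter $\xi\setminus\tilde\xi$ only if $x\in\xi\setminus\tilde\xi$, or $y-x\in\xi'\setminus\tilde\xi'$, or $y=y'+rm$ with $y'\in\xi$ and $m\ne0$. By Lemma~\ref{lemTree},
\[
\partial_t\Gamma_t\le2R_t\Gamma_t+\sum_{x,y'}\sum_{m\ne0}\rho_t(x,y')\tau_t(y'+rm-x)\le2R_t\Gamma_t+nD_tW_t .
\]
Since $\Gamma_0=0$ and $\partial_tD_t=R_tD_t$, this gives \eqref{deficit}.
\end{proof}

\section{Proof of Theorem~\ref{thmOU}}\label{secOU}

In this section and the next, we take Theorems~\ref{thmLattice} and~\ref{thmTorus} as given. Let $t=t_c+\lambda a/\sqrt V$ and
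\[
A=V^{1/200},\quad w=a\sqrt V,\quad h=\frac1{Aw},\quad s=t_c-\frac{Aa}{\sqrt V},\quad R=R_s,\quad p=1-\e^{-(t-s)} .
\]
Then $hV=1/(t_c-s)$, so $R=hV(1+O(A^{-2}))\asymp w/A$. Theorem~\ref{thmTorus} applies with $\varepsilon\asymp A^{-2}$, and
\begin{equation}\label{inputs}
phV=1+\frac\lambda A+O(A^{-2}),\qquad\sum_{y\in\T}|\tau_s^\T(y)-h|\le\frac{CR}{A^2},\qquad D_s^\T=(1+o(1))\frac{hV}z .
\end{equation}
By Proposition~\ref{prCoupling}, the moment bounds of Theorem~\ref{thmLattice}(b) also hold on the torus.

Let $\P^\circ$ be the law of the chain started from $\pi$ conditioned on all fitnesses exceeding $s$. Let $0=\sigma_0<\sigma_1<\dots$ be the times at which all fitnesses exceed $s$. Under $\P^\circ$, the configurations at these times form a stationary Markov chain. Let $\F_i$ be the history up to time $\sigma_i$, and put
\[
Z_i=N_{\sigma_i},\qquad x_i=Z_i/w,\qquad\Delta=x_1-x_0 .
\]
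We write $\err$ for any function of the configuration at time $0$ such that $\E^\circ|\err|\to0$, and $\err_i$ for its value at time $\sigma_i$.

\begin{proposition}[One step of the observed chain]\label{prStep}
We have $\E^\circ x_0^2=O(1)$, $\ \E^\circ|\Delta|^3=o(h)$, and
\[
\E^\circ[\Delta\mid\F_0]=h\big(\lambda-x_0+A\one_{\{x_0=0\}}+\err\big).
\]
Both $\E^\circ[\Delta^2\mid\F_0]$ and ${\rm Var}^\circ(\Delta\mid\F_0)$ are of the form $h(2+\err)$.
\end{proposition}

\begin{proof}
Let $v$ be the location of the minimum at time $0$, and let $S$ be the set of sites other than $v$ with fitness at most $t$. Condition on the past of the stationary chain, as recorded by $\mathcal G_0$, and on the location and value of the minimum. This value exceeds $s$. So Lemma~\ref{lemLock} shows that, under this conditioning,
\begin{equation}\label{dom}
\text{sites belong to $S$ independently, each with probability at most $p$.}
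\end{equation}
The first $s$-avalanche has range $v+\xi$, where $\xi$ is a copy of $\xi_s^\T$ independent of the past. We have
\[
Z_1-Z_0=B-\one_{\{Z_0>0\}}-K,\qquad K=|S\cap(v+\xi)|,
\]
where $B$ is the number of fitnesses in $(s,t]$ that the avalanche leaves in its range. Given $\F_0$ and $\xi$, the law of $B$ is ${\rm Bin}(|\xi|,p)$. By \eqref{inputs}, \eqref{consts} and Theorems~\ref{thmLattice} and~\ref{thmTorus},
\[
\E^\circ B=1+\lambda/A+O(A^{-2}),\qquad\E^\circ B^2=(2a^2+o(1))R,\qquad\E^\circ B^3\le CR^2 .
\]
By \eqref{dom}, $K$ is stochastically smaller than $B$. In particular, $\E^\circ|\Delta|^3\le CR^2/w^3\le Ch/A$.

Next,
\[
\E^\circ[K\mid\F_0]=h|S|+\eta,\qquad|\eta|\le\sum_{y\in S}|\tau_s^\T(y-v)-h| .
\]
Since $pV\asymp Aw$, it follows from \eqref{inputs} and \eqref{dom} that
\[
\E^\circ|\eta|\le CA^{-2},\qquad\E^\circ Z_0\le CAw,\qquad\E^\circ[Z_0|\eta|]\le CA^{-2}(2+pV)\le Cw/A .
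\]
As $h|S|=x_0/A+O(h)$, we obtain
\begin{equation}\label{drift}
\E^\circ[Z_1-Z_0\mid\F_0]=\frac{\lambda-x_0}A+\one_{\{Z_0=0\}}-\eta+O(A^{-2}).
\end{equation}
Division by $w$ gives the formula for $\E^\circ[\Delta\mid\F_0]$.

By stationarity, \eqref{drift} and the bound $\E^\circ(Z_1-Z_0)^2\le CR\le Cw/A$,
\[
0=\E^\circ[Z_1^2-Z_0^2]=\frac{2w}A\,\E^\circ[x_0(\lambda-x_0)]+O(w/A).
\]
Hence $\E^\circ x_0^2=O(1)$. It follows that $\E^\circ K=O(1/A)$, and so
\[
\E^\circ K^2\le(\E^\circ K\;\E^\circ K^3)^{1/2}=o(R).
\]
By the Cauchy--Schwarz inequality, the conditional second moment and the conditional variance of $Z_1-Z_0$ both differ from $\E^\circ B^2$ by $o(R)$ in $L^1$. Finally, $2a^2R/w^2=(2+o(1))h$.
\end{proof}

\begin{lemma}[Between the observation times]\label{lemBetween}
For every fixed $U$, in $\P^\circ$-probability,
\[
\sup_{u\le U}\Big|\frac{z\sigma_{\lfloor u/h\rfloor}}V-u\Big|\to0\qquad\text{and}\qquad\max_{i\le U/h}\ \max_{\sigma_i<j\le\sigma_{i+1}}\frac{|N_j-Z_i|}w\to0 .
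\]
\end{lemma}

\begin{proof}
The increments of $\sigma_i$ are i.i.d., with mean $(1+o(1))hV/z$ and variance at most $CR^3=o(hV^2)$. The first claim follows from Kolmogorov's inequality.

For $\sigma_i<j\le\sigma_{i+1}$ we have $-1-K_i\le N_j-Z_i\le N_j'$. Here $K_i$ is distributed as $K$, and $N'_j$ counts the sites refreshed during $(\sigma_i,j]$ whose fitness at time $j$ is at most $t$. For fixed $\epsilon>0$ we have $\P^\circ(K>\epsilon w)\le CR^2/(\epsilon w)^3=o(h)$. A union bound takes care of the $K_i$.

We first estimate $N'_j$ for the stationary chain. For $u\le s$, let $\Xi_u$ be the set of sites refreshed up to time $j$ by the $u$-avalanche that contains update $j$. This avalanche began with a minimum larger than $u$, so $Y_j(x)>u$ for all $x\notin\Xi_u$. By Lemma~\ref{lemLock}, given $\mathcal G_j$, the variable $N'_j$ is a sum of independent indicators with mean at most
\begin{equation}\label{condmean}
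\sum_{x\in\Xi_s}(t-Y_j(x))_+\le\int_0^s|\Xi_u|\,du+(t-s)|\Xi_s| .
\end{equation}
The ratio $D_u^\T/D_u=\exp(-\int_0^u\Gamma)$ is non-increasing, so it is at least $1/2$ for $u\le s$ and $r$ large. By Theorem~\ref{thmLattice}(b) and the Cauchy--Schwarz inequality,
\[
\E|\Xi_u|^m\le\E\big[T_u^\T|\xi_u^\T|^m\big]/D_u^\T\le C_mR_u^{2m}.
\]
By Minkowski's inequality, the $L^m$ norm of \eqref{condmean} is at most $C_mR$. The same then holds for $N'_j$. Taking $m=300$, we find that $N_j'>\epsilon w$ has stationary probability $O(A^{-300})=O(V^{-3/2})$.

Under $\P^\circ$, the expected number of such times $j$ in one $s$-avalanche is $D_s^\T$ times this probability. Since $D_s^\T/h=O(V)$, the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmOU}]
\emph{Step 1.} We prove that $x_{\lfloor\cdot/h\rfloor}$ converges under $\P^\circ$. By Proposition~\ref{prStep}, $x_i=y_i+\Lambda_i$, where
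\[
y_i=x_0+\mathcal M_i+h\sum_{k<i}(\lambda-x_k)+h\sum_{k<i}\err_k,\qquad\Lambda_i=\frac1w\,\#\{k<i\colon x_k=0\},
\]
and $\mathcal M$ is a martingale. By stationarity, $h\sum_{k\le U/h}|\err_k|\to0$ in $L^1$. The predictable variation of $\mathcal M_{\lfloor u/h\rfloor}$ converges to $2u$, and the bound on third moments gives the Lindeberg condition. The variables $x_0$ are tight. Along a subsequence on which they converge, the martingale central limit theorem \cite[Section~7.1]{EK} shows that $(x_0,\mathcal M_{\lfloor\cdot/h\rfloor})$ converges to $(X_0,\sqrt2\,\mathcal B)$, with $\mathcal B$ independent of $X_0$.

Since $x_k\ge0$, and since $\Lambda$ grows by $1/w$ only after a zero of $x$,
\[
0\le\Lambda_i-\max_{k\le i}(-y_k)_+\le1/w .
\]
So $x$ is within $1/w$ of the Skorokhod reflection of $y$. Replacing the sum of $h(\lambda-x_k)$ by an integral costs at most $h(|\lambda|+V/w)=O(1/A)$. The reflection map is Lipschitz in the supremum norm, and the drift is linear. By Gronwall's inequality, $x_{\lfloor\cdot/h\rfloor}$ therefore converges to the solution of \eqref{OU} started from $X_0$. The limit is stationary because $(x_i)$ is. Hence $X_0$ has the invariant law, and the whole sequence converges.

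\emph{Step 2.} By Lemma~\ref{lemBetween}, $N_{\lfloor\cdot V/z\rfloor}/w$ has the same limit under $\P^\circ$. To pass to the stationary chain, let $m=\lfloor1/h\rfloor$. The stationary expectation of a bounded functional $\Phi$ of the future trajectory equals
\[
\frac1{mD_s^\T}\,\E^\circ\sum_{j<\sigma_m}\Phi(\text{trajectory from time }j).
\]
Here $\sigma_m/(mD_s^\T)\to1$ in $L^2$, and $mD_s^\T=(1+o(1))V/z$. So, up to $o(1)$ in total variation, the stationary chain is the $\P^\circ$-chain shifted by an independent uniform time in $[0,V/z]$. Such a shift does not change the limit, which is continuous and stationary.
\end{proof}

\section{Proof of Theorem~\ref{thmAval}}\label{secAval}

\begin{proof}[Proof of Theorem~\ref{thmAval}(a)]
The variables $x_0$ are bounded in $L^2$, so $\E^\circ x_0\to I_1(\lambda)/I_0(\lambda)$. Integration by parts gives $I_1=\lambda I_0+1$. Since $\E^\circ\Delta=0$, Proposition~\ref{prStep} yields
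\begin{equation}\label{zero}
A\,\P^\circ(x_0=0)=\E^\circ x_0-\lambda+o(1)\to1/I_0(\lambda).
\end{equation}
By \eqref{Kac}, $1/D_t^\T=\P^\circ(x_0=0)/D_s^\T$. By \eqref{inputs}, $AD_s^\T=(1+o(1))\sqrt V/(az)$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmAval}(b)]
Let $\varphi(x)=I_{\theta-1}(\lambda-x)/I_{\theta-1}(\lambda)$. This function and its derivatives are bounded on $[0,\infty)$. The identity $I_{\theta+1}(\mu)-\mu I_\theta(\mu)=\theta I_{\theta-1}(\mu)$ gives
\[
\varphi''+(\lambda-x)\varphi'=\theta\varphi,\qquad\varphi(0)=1,\qquad\varphi'(0)=-I_\theta(\lambda)/I_{\theta-1}(\lambda).
\]
The variable $\zeta=\theta z\sigma_1/V$ is independent of $\F_0$. It satisfies $\E^\circ\zeta=(\theta+o(1))h$ and $\E^\circ\zeta^2=o(h)$. By Taylor's formula,
\[
\e^{-\zeta}\varphi(x_1)-\varphi(x_0)=\varphi'(x_0)\Delta+\tfrac12\varphi''(x_0)\Delta^2-\zeta\varphi(x_0)+O\big(|\Delta|^3+\zeta|\Delta|+\zeta^2\big).
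\]
Hence, by Proposition~\ref{prStep},
\begin{equation}\label{Dynkin}
\E^\circ\big[\e^{-\zeta}\varphi(x_1)-\varphi(x_0)\mid\F_0\big]=w^{-1}\varphi'(0)\one_{\{x_0=0\}}+h\err .
\end{equation}

Let $\nu=\min\{i\ge1\colon x_i=0\}$. Given $x_0=0$, the time $\sigma_\nu$ has the law of $T_t^\T$. Multiply the version of \eqref{Dynkin} at step $i$ by $\e^{-\theta z\sigma_i/V}$, and sum over $i<\nu$. This gives
\[
\Big|\E\,\e^{-\theta zT_t^\T/V}-1-\frac{\varphi'(0)}w\Big|\le h\,\E^\circ\Big[\sum_{i<\nu}|\err_i|\;\Big|\;x_0=0\Big]=\frac{h\,\E^\circ|\err|}{\P^\circ(x_0=0)},
\]
where the equality is Kac's cycle formula. By \eqref{zero}, the right side is $o(hA)=o(1/w)$. This proves the first statement.

For $\lambda=0$, the substitution $u=\e^{-2y}$ shows that
\[
\theta\int_0^\infty\e^{-\theta y}\sqrt{\frac2{\pi(\e^{2y}-1)}}\,dy=\frac{\sqrt2\,\Gamma((\theta+1)/2)}{\Gamma(\theta/2)}=\frac{I_\theta(0)}{I_{\theta-1}(0)} .
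\]
So the non-increasing functions $y\mapsto w\,\P(T^\T_{t_c}>yV/z)$ have Laplace transforms that converge to that of the claimed limit. The limit is continuous, and pointwise convergence follows from the continuity theorem.
\end{proof}

\section{Proof of Theorem~\ref{thmLattice}}\label{secLattice}

\begin{proof}[Proof of Theorem~\ref{thmLattice}(a)]
Lemma~\ref{lemTree}(a), the bound $R_t\le nD_t$ and \eqref{IR} at $k=0$ give $R_t\asymp D_t\asymp(t_c-t)^{-1}$. By Lemma~\ref{lemTree} and \eqref{IR},
\[
\hat O_t(0)\le nD_t\,G_t^{*3}(0)\le CD_t\int\hat g_t(k)^3\,dk\le CD_t^{7/4}\int|k|^{-9/2}\,dk\le CD_t^{7/4},
\]
because $d\ge5$. By \eqref{eqg} and \eqref{eqtau},
\[
\partial_t\frac1{R_t}=-1+\frac{\hat O_t(0)}{R_t^2},\qquad\partial_t\frac{R_t}{D_t}=-\frac{\hat O_t(0)}{D_t}.
\]
Integration over $[t,t_c)$ gives both estimates. The limit $z$ is positive since $R_t\asymp D_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmLattice}(b) and existence of $a$]
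Let $\mu_m=\E|\xi_t|^m$. By \eqref{jump},
\[
\partial_t\mu_m\le\sum_{j=1}^m\binom mj\mu_{m-j+1}\,\mu_j .
\]
The same inequality holds for the moments of $\min(|\xi_t|,K)$, for any constant $K$, so finiteness need not be assumed. For $m=2$ the right side is $3R_t\mu_2$. Thus $\mu_2/D_t^3$ is non-increasing, and the limit $a$ exists and is finite. For $m\ge3$, induction gives $\partial_t\mu_m\le(m+1)R_t\mu_m+C_mD_t^{2m}$. Hence
\[
\mu_m\le C_mD_t^{m+1}\Big(1+\int_0^tD_u^{m-1}du\Big)\le C_mD_t^{2m-1}.
\]
Similarly, again after truncation,
\[
\partial_t\E T_t^2\le R_t\E T_t^2+2D_t\E[|\xi_t|T_t]\le R_t\E T_t^2+CD_t^{5/2}(\E T_t^2)^{1/2}.
\]
So $\partial_t(\E T_t^2/D_t)^{1/2}\le CD_t^2$, and therefore $\E T_t^2\le CD_t^3$.

To show that $a>0$ we use a Cram\'er--Rao bound. Pass to uniform fitnesses and to the level $b=1-\e^{-t}$. For each new fitness, toss a coin with success probability $b$ to decide whether it is below $b$. If so, take it to be $b$ times an independent uniform variable. The avalanche is then a function of the coins and of these uniform variables, and this function does not depend on $b$.

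Let $\Sigma$ be the number of successes in the avalanche minus $bnT_t$. By Wald's second identity, $\E\Sigma^2=b(1-b)nD_t$. For every $j$,
\[
\frac d{db}\E\big[|\xi_t|;T_t\le j\big]=\frac{\E[|\xi_t|\Sigma;T_t\le j]}{b(1-b)}\le\Big(\frac{nD_t\,\E|\xi_t|^2}{b(1-b)}\Big)^{1/2}.
\]
We integrate and let $j\to\infty$. For $t_c/2\le s<t<t_c$ this gives
\[
R_t-R_s\le C(t-s)\big(D_t\,\E|\xi_t|^2\big)^{1/2}.
\]
Take $t_c-s=2(t_c-t)$. By part (a), $\E|\xi_t|^2\ge cR_t^3$ for $t$ close to $t_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmLattice}(c)]
Let $\phi(y)=\cosh(\theta y_1)-1$ with $0<\theta\le1$, and let $\Psi_t=\sum_y\tau_t(y)\phi(y)$. The average of $\phi(x+y)$ and $\phi(x-y)$ is at most $\phi(x)+\phi(y)+\phi(x)\phi(y)$, and this remains true when $\phi$ is truncated. By \eqref{eqtau} and symmetry, $\partial_t\Psi_t\le2R_t\Psi_t+\Psi_t^2$. Therefore
\[
\frac{D_t^2}{\Psi_t}\ge\frac1{\Psi_0}-\int_0^tD_u^2\,du\ge\frac c{\theta^2}-CD_t .
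\]
If $\theta$ is a small multiple of $D_t^{-1/2}$, then $\Psi_t\le CD_t$. The claim follows from Markov's inequality, applied to each coordinate.
\end{proof}

\section{Proof of Theorem~\ref{thmTorus}}\label{secTorus}

Let $\T^*=(2\pi/r)\Z^d\cap(-\pi,\pi]^d$. For a summable function $f$ on $\Z^d$, let
\[
\bar f(x)=\sum_{m\in\Z^d}f(x+rm)=\frac1V\sum_{k\in\T^*}\hat f(k)\e^{-ik\cdot x}
\]
be its periodization. We first bound the diagram in \eqref{deficit}, and then show that $\bar\tau_s$ is nearly constant.

\subsection{Preparatory lemmas}

\begin{lemma}[The wrapping diagram]\label{lemWrap}
If $D_t\le V$, then
\[
W_t\le C\big(D_t^3/V+D_t^{3/4}\big)\qquad\text{and}\qquad W_t\le CD_t^3V^{-0.98}.
\]
\end{lemma}

\begin{proof}
We have $W_t\le V^{-1}\sum_{k\in\T^*}|\hat G_t(k)|^3$. The term $k=0$ is at most $CD_t^3/V$. For the others we use $|\hat G_t(k)|^3\le CD_t^{3/4}|k|^{-9/2}$ and $d\ge5$. This proves the first bound.

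For the second bound, we use that a long displacement under $G_t$ needs a long jump of $M_t$, and that such a jump can again be bounded in terms of $G$. Write $f^{>\varrho}(y)=f(y)\one_{\{|y|>\varrho\}}$. Call a function \emph{negligible} if its total mass is smaller than every power of $1/V$, uniformly in the levels involved. Write $\preceq$ for an inequality that holds up to a negligible function. Define $u_0$ by $D_{u_0}=r^{1.98}$, and put
\[
Q=\lceil\log^2V\rceil,\qquad H=\int_{u_0}^tG_u\,du,
\]
with $H=0$ if $t\le u_0$.

Let $u\le t$ and $\varrho\ge r^{0.999}$. In the expansion $G_u=\sum_jq*M_u^{*j}/j!$, the terms with $j>Q$ are negligible, because $M_u$ has mass at most $\log V$. In the other terms, a displacement larger than $\varrho$ requires one of the $j$ jumps to be larger than $\varrho/(2Q)$. Summing over the choice of this jump gives $G_u^{>\varrho}\preceq G_u*M_u^{>\varrho/(2Q)}$.

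By Lemma~\ref{lemTree}(b), $M_u\le M_{u_0}+H$. The function $M_{u_0}^{>\varrho/(2Q)}$ is negligible by Theorem~\ref{thmLattice}(c). Hence
\[
G_u^{>\varrho}\preceq G_u*H^{>\varrho/(2Q)},\qquad\text{and, integrating over $u$,}\qquad H^{>\varrho}\preceq H*H^{>\varrho/(2Q)} .
\]
We apply the first inequality once and the second $d-1$ times, and obtain $G_t^{>r/4}\preceq G_t*H^{*d}$.

By \eqref{IR}, $|\hat H(k)|\le C\min(\log V,\,r^{-1.98}|k|^{-2})$. Therefore
\[
\max_x\overline{H^{*d}}(x)\le\frac{C\log^dV}V\sum_{m\in\Z^d}\min\big(1,r^{0.02}|m|^{-2}\big)^d\le\frac{C\log^dV}{V^{0.99}} .
\]
If three displacements add up to $rm\ne0$, then one of them is larger than $r/4$. So, up to a negligible error, $W_t\le3(nD_t)^3\max_x\overline{H^{*d}}(x)$. The second bound follows.
\end{proof}

\begin{lemma}[Equidistribution]\label{lemEqui}
If $V^{0.49}\le R_s\le V^{1/2}$, then
\[
\sum_{y\in\T}|\bar\tau_s(y)-R_s/V|\le CR_sV^{-0.03}.
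\]
\end{lemma}

\begin{proof}
For $u\le v<t_c$, the function $\tau_u*\exp_*(M_v-M_u)$ dominates $\tau_v$ and has mass $R_uD_v/D_u$. By Theorem~\ref{thmLattice}(a),
\begin{equation}\label{restart}
\big\|\tau_v-\tau_u*\exp_*(M_v-M_u)\big\|_1\le CD_u^{-1/4}R_v .
\end{equation}
We use this twice. First take $D_u=V^{0.02}$. For $k\in\T^*\setminus\{0\}$ we have $\hat g_v(k)\le Cr^2\le CV^{0.4}$ and $\hat g_u(k)\ge1/D_u$. So, if $D_v\ge V^{0.45}$,
\begin{equation}\label{gap}
|\hat\tau_v(k)|\le R_u\frac{\hat g_v(k)}{\hat g_u(k)}+CD_u^{-1/4}R_v\le CV^{0.44}+CV^{-1/200}R_v\le CV^{-1/200}R_v .
\end{equation}

Now take $D_u=V^{0.45}$ and $v=s$. By \eqref{restart}, $\tau_s/R_s$ is within $CV^{-0.1}$ in $\ell^1$ of the convolution of $\tau_u/R_u$ with a compound Poisson law. The number of jumps in this law has mean $\log(D_s/D_u)\ge0.04\log V-C$. It is thus at least $200$, except with probability $CV^{-0.03}$.

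By \eqref{gap}, the characteristic function of one jump is at most $CV^{-1/200}$ in absolute value on $\T^*\setminus\{0\}$. By Parseval's identity and the Cauchy--Schwarz inequality, the sum of $200$ jumps, taken modulo $r$, has $\ell^1$ distance at most $CV^{-1/2}$ from the uniform law. Further convolution does not increase this distance.
\end{proof}

\subsection{Completion of the proof}

Let $t\le s$. In \eqref{deficit} we change variables to $D=D_u$, so that $du\asymp dD/D^2$. We use the second bound of Lemma~\ref{lemWrap} for $D\le V^{0.45}$, and the first bound for larger $D$. This gives
\[
\Gamma_t\le CD_t^2\Big(V^{0.45-0.98}+\frac{D_t}V+V^{-0.45\cdot5/4}\Big)\le CD_t^2\Big(\frac{D_t}V+V^{-0.53}\Big).
\]
Since $D_s\le C\sqrt V$, it follows that $\Gamma_s\le C\varepsilon R_s$ and $\int_0^s\Gamma_t\,dt\le C\varepsilon$.

By Proposition~\ref{prCoupling}, $\tau_s^\T\le\bar\tau_s$, and the masses of these functions differ by $\Gamma_s$. Together with Lemma~\ref{lemEqui}, this proves the first estimate. The second holds because $D_s^\T/D_s=\exp(-\int_0^s\Gamma_t\,dt)$. Finally, $|\xi_s^\T|\le|\xi_s|$ in the coupling, so
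\[
0\le\E|\xi_s|^2-\E|\xi_s^\T|^2\le2\,\E\big[|\xi_s|(|\xi_s|-|\xi_s^\T|)\big]\le2\big(\Gamma_s\,\E|\xi_s|^3\big)^{1/2}\le C\sqrt\varepsilon R_s^3 .
\]
As $\E|\xi_s|^2\asymp R_s^3$, the third estimate follows.\qed

\section{Proof of Theorem~\ref{thmIR}}\label{secIR}

This section uses only Section~\ref{secPrel}. Constants are now absolute in the nearest-neighbor model. In the spread-out model they may depend on $d$ and $n$, but not on $L$. Integrals over $k$ are taken with respect to normalized Lebesgue measure.

\subsection{The small parameter}

Let $\ell$ be the largest norm of a point in the support of $q$, and let $\omega(k)=1-\hat q(k)/n\in[0,2]$. The explicit form of $\hat q$ gives, in both models,
\begin{equation}\label{omega}
\omega(k)\ge c\min\big(1,\ell^2|k|^2/d\big).
\end{equation}
Define
\[
\beta=\frac1{n^2}\int\hat q(k)^2\,|\hat J(k)|\,\omega(k)^{-9/4}\,dk .
\]

In the nearest-neighbor model, $\hat J(k)=2\sum_i\cos k_i$, so $\int(1+|\hat J|)^6\le Cd^3$. Also, $\int\omega^{-9/2}$ is bounded uniformly in $d\ge10$. To see this, write $|k|^2/d$ as an average over sets of ten coordinates, and use convexity to reduce to $d=10$. By the Cauchy--Schwarz inequality, $\beta\le Cd^{-1/2}$.

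In the spread-out model with $d\ge5$,
\[
\beta\le C\|J\|_2+C\int_{|k|\le1/L}(L|k|)^{-9/2}\,dk\le CL^{-d/2}.
\]
It therefore suffices to prove \eqref{IR} when $\beta$ is small.

\subsection{The bootstrap}

Let $F=1/\hat g$. By \eqref{eqg} and \eqref{eqtau}, $\partial_tF=-\hat\tau F$ and $\partial_t^2F=\hat OF$. The term $x=y$ in the definition of $O(y)$ equals $\tau(y)$. Writing $O=\tau+O^\circ$, we get $\partial_t^2F+\partial_tF=\hat O^\circ F$.

From now on we index all quantities by $b=1-\e^{-t}$, and put $b_c=1-\e^{-t_c}$ and $P_b=O_b^\circ/(1-b)^2$. The equation becomes $\partial_b^2F_b=\hat P_bF_b$, so that
\begin{equation}\label{Volterra}
F_b(k)=1-b\,\hat q(k)+\int_0^b(b-u)\hat P_u(k)F_u(k)\,du\qquad(b<b_c).
\end{equation}

\begin{lemma}[Improvement of the bounds]\label{lemBoot}
Let $b<b_c$. Suppose that, for all $u\le b$ and all $k$,
\begin{equation}\label{hyp}
-\partial_uF_u(0)\ge\tfrac34n,\qquad F_u(k)\ge\tfrac14\omega(k).
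\end{equation}
If $\beta$ is small enough, then $-\partial_bF_b(0)\ge\frac45n$ and $F_b(k)\ge\frac13\omega(k)$ for all $k$.
\end{lemma}

\begin{proof}
Since $F_u(0)=1/D_u>0$, the first hypothesis implies, for $u\le b$,
\begin{equation}\label{change}
b\le\frac4{3n}\le\frac23,\qquad b-u\le\frac4{3nD_u},\qquad du\le\frac4{3n}\,\frac{dD_u}{D_u^2}.
\end{equation}

\emph{Step 1.} We bound $P_u$, omitting the index $u$. By Lemma~\ref{lemTree},
\[
P\le9\,\kappa*g*\Pi,\qquad\Pi(y)=G(y)H(y),\qquad H=G*J*g .
\]
The second hypothesis and the bound $\hat g\le D$ give
\[
\Theta:=\sup_y(G*H)(y)\le\int\hat q^2\,|\hat J|\,\hat g^3\,dk\le C\beta n^2D^{3/4}.
\]
Since $\sum_y\Pi(y)\le\Theta$,
\begin{equation}\label{P0}
\hat P(0)\le C\beta n^2D^{7/4}.
\end{equation}

We also need second moments. By \eqref{eqtau} and symmetry, the logarithmic derivative in $t$ of $\sum_y|y|^2\tau(y)$ is at most $2R$. (As before, truncate $|y|^2$ first.) So this sum is at most $n\ell^2D^2$. By \eqref{eqg} and \eqref{change},
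\[
\varsigma^2:=\sum_y|y|^2M(y)=\frac1D\sum_y|y|^2g(y)\le4\ell^2D .
\]
In the expansion $G=\sum_jq*M^{*j}/j!$ we use
\[
|y_0+\dots+y_j|^2\le(j+1)\big(\ell^2+|y_1|^2+\dots+|y_j|^2\big).
\]
With $M_2(y)=|y|^2M(y)$, this gives
\[
|y|^2G(y)\le\Big(\ell^2(\delta_0+M)*G+M_2*(2\delta_0+M)*G\Big)(y).
\]
Hence $\sum_y|y|^2\Pi(y)\le(2+\log D)(\ell^2+\varsigma^2)\Theta$. Variances add under convolution, so
\[
\sum_y|y|^2P(y)\le C\beta n^2\ell^2D^{11/4}(1+\log D).
\]
By symmetry, $\hat P(0)-\hat P(k)\le\frac{|k|^2}{2d}\sum_y|y|^2P(y)$. This difference is also at most $2\hat P(0)$. Using \eqref{omega}, we conclude that
\begin{equation}\label{Pk}
0\le\hat P(0)-\hat P(k)\le C\beta n^2\omega(k)D^{11/4}(1+\log D).
\end{equation}

\emph{Step 2.} The integral $\int_1^\infty D^{-5/4}(1+\log D)\,dD$ is finite. So \eqref{change}, \eqref{P0} and \eqref{Pk} give
\begin{gather*}
\int_0^b\hat P_u(0)F_u(0)\,du\le C\beta n,\qquad\int_0^b(b-u)\hat P_u(0)\,du\le C\beta,\\
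\int_0^b(b-u)\big(\hat P_u(0)-\hat P_u(k)\big)F_u(0)\,du\le C\beta\,\omega(k).
\end{gather*}
The first bound and \eqref{Volterra} give $-\partial_bF_b(0)\ge(1-C\beta)n$.

Now fix $k$ and let $f_u=F_u(k)-F_u(0)\ge0$. By \eqref{Volterra},
\[
f_b=bn\,\omega(k)+\int_0^b(b-u)\hat P_u(k)f_u\,du-\int_0^b(b-u)\big(\hat P_u(0)-\hat P_u(k)\big)F_u(0)\,du,
\]
and the same holds at every smaller level. Thus $\max_{u\le b}f_u\le\frac43\omega(k)+C\beta\max_{u\le b}f_u$, so this maximum is at most $2\omega(k)$. Inserting this bound gives $f_b\ge(bn-C\beta)\omega(k)$.

Finally, $F_b(0)\ge(1-bn)_+$ by \eqref{Volterra}, and $\omega\le2$. Therefore
\[
F_b(k)\ge\Big(\tfrac12(1-bn)_++bn-C\beta\Big)\omega(k)\ge\big(\tfrac12-C\beta\big)\omega(k).\qedhere
\]
\end{proof}

The improved bounds hold at $b=0$, and both $\partial_bF_b(0)$ and $\max_k\omega(k)/F_b(k)$ are continuous on $[0,b_c)$. By Lemma~\ref{lemBoot}, \eqref{hyp} therefore holds for all $u<b_c$. By \eqref{change}, $b_c\le2/3$, so $t_c<\infty$. Moreover,
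\[
F_b(k)\ge\max\big(F_b(0),\tfrac14\omega(k)\big)\ge\max\big(\tfrac34n(b_c-b),\tfrac14\omega(k)\big).
\]
Together with \eqref{omega}, this is \eqref{IR}.\qed

\end{document}
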